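\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\title{Completeness of eigenfunctions for non-self-adjoint elliptic operators on compact manifolds with multiplicative random perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{remark}[theo]{Remark}
\newenvironment{proof}{\par\noindent{\bf Proof.}}{\hfill$\Box$\medskip}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Pro}{{\bf P}}
\newcommand{\tr}{\mathrm{tr\,}}
\begin{document}
\maketitle

\begin{abstract}
We consider an elliptic differential operator on a compact manifold whose principal symbol omits one direction in the complex plane. We show that after addition of a Gaussian random potential, the generalized eigenfunctions are almost surely complete, and every $L^2$ function is the Abel sum of its eigenfunction expansion. No symmetry is assumed, and the dimension dependent angle condition of Keldysh and Agmon is not needed. The main step is a probabilistic resolvent estimate in which the general exponent $h^{-n}$ is replaced, up to logarithms, by the optimal one $h^{-1}$.

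\medskip\par\centerline{\bf R\'esum\'e}
Pour un op\'erateur elliptique sur une vari\'et\'e compacte dont le symbole principal \'evite une demi-droite, nous montrons qu'apr\`es l'ajout d'un potentiel al\'eatoire, les fonctions propres g\'en\'eralis\'ees forment presque s\^urement un syst\`eme complet.
\end{abstract}

\tableofcontents

\section{Introduction}\label{int}

The starting point of this work is the paper \cite{Sj2} by J.~Sj\"ostrand. Following \cite{Ha,HaSj,Sj1}, he showed that the eigenvalues of a non-self-adjoint semi-classical elliptic operator on a compact manifold, equal to its own transpose, obey Weyl's law once a small random potential has been added. W.~Bordeaux Montrieux and Sj\"ostrand \cite{BoSj} deduced almost sure Weyl asymptotics for large eigenvalues. See \cite{NoVo,Be} for some later developments. Weyl's law is one of the two basic facts about self-adjoint elliptic operators. The other is that every function can be expanded in eigenfunctions. Our aim is to show that a random potential restores that property too.

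Let $X$ be a smooth compact connected Riemannian manifold of dimension $n\ge 2$, with smooth and possibly empty boundary. Let $P^0$ be a scalar differential operator on $X$ of order $m\ge 1$, with smooth complex coefficients and principal symbol $p_m$. As in \cite{Sj2} we assume that $P^0$ is elliptic and that $p_m(T^*X)\ne\C$. After multiplication by a constant, this means that for some $\theta_0\in\,]0,\pi[$,
\begin{equation}\label{int.1}
p_m(x,\xi)\ne 0,\quad |\arg p_m(x,\xi)|<\theta_0,\qquad \xi\ne 0.
\end{equation}
Since $n\ge 2$, the order $m$ is then even. We impose Dirichlet conditions if there is a boundary, so the domain is ${\cal D}=H^m(X)\cap H_0^{m/2}(X)$.

Let $\widetilde X$ be a closed Riemannian manifold of dimension $n$ containing $X$. Let $\epsilon_j$ be an orthonormal basis of eigenfunctions of $1-\Delta$ on $\widetilde X$, with eigenvalues $\mu_j^2$, $\mu_j\ge 1$. The random potential is the restriction to $X$ of
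\begin{equation}\label{int.2}
q=\sum_j\sigma_j\alpha_j\epsilon_j,\qquad C^{-1}\mu_j^{-s}\le\sigma_j\le C\mu_j^{-s_0}.
\end{equation}
Here the $\alpha_j$ are independent standard complex Gaussian variables and $n<s_0\le s$ are arbitrary. We may take $s$ to be an integer. Almost surely $q\in H^{s'}$ for all $s'<s_0-n/2$. In particular $q$ is continuous, and $P_q=P^0+q$ has discrete spectrum. Our main result is:

\begin{theo}\label{int1}
Assume (\ref{int.1}), (\ref{int.2}). Then the following holds almost surely.

\smallskip\noindent
(i) The generalized eigenfunctions of $P_q$ span a dense subspace of $L^2(X)$.

\smallskip\noindent
(ii) For every $\nu>0$ there is a constant $C$ such that
\begin{equation}\label{int.3}
\Vert(P_q-z)^{-1}\Vert\le\exp\big(C|z|^{1/m}(\ln|z|)^{n+4}\big)
\end{equation}
whenever $|z|\ge C$ and $\mathrm{dist\,}(z,\sigma(P_q))\ge|z|^{-\nu}$.

\smallskip\noindent
(iii) Let $Q=P_q+c$, with $c>0$ large enough. There are radii $r_0=0$ and $r_k\in\,]k,k+1[$, $k\ge 1$, with the following property. Let $\Pi_k$ be the spectral projection of $Q$ for the annulus $r_{k-1}<|z|<r_k$, and let $1/m<\gamma<\pi/(2\theta_0)$. Then $\sum_k\Vert e^{-tQ^\gamma}\Pi_k\Vert<\infty$ for every $t>0$, and
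\begin{equation}\label{int.4}
u=\lim_{t\to 0+}\sum_{k=1}^\infty e^{-tQ^\gamma}\Pi_ku\quad\hbox{in }L^2,\qquad u\in L^2(X).
\end{equation}
\end{theo}

The interval for $\gamma$ is never empty. When $\theta_0<\pi/2$ we can take $\gamma=1$, so the eigenfunction expansion of the heat semigroup converges in norm for all positive times.

\begin{cor}\label{int2}
Under the assumption (\ref{int.1}), the potentials $V\in C^\infty(X)$ for which $P^0+V$ has a complete system of generalized eigenfunctions form a dense $G_\delta$ subset of $C^\infty(X)$.
\end{cor}

The classical results on this problem are due to Keldysh \cite{Ke}, Browder \cite{Br}, Agmon \cite{Ag} and, for Abel summation, Lidskii \cite{Li}. They give completeness when the rays avoided by $p_m$ divide the plane into angles of opening less than $\pi m/n$. Thus (\ref{int.1}) alone suffices when $m\ge 2n$, but for an operator of fixed order in high dimension the principal symbol has to be nearly real. For instance, these results do not cover all operators $-\mathrm{div\,}a(x)\nabla$ with $\mathrm{Re\,}a>0$ in dimension 3. The restriction comes from the fact that the general bounds on the resolvent have order $n/m$ in $z$. In (\ref{int.3}) the order is $1/m$, as for an ordinary differential operator. For operators far from self-adjoint ones, see also Agranovich and Markus \cite{AgMa}. We do not know of any earlier completeness theorem, generic or not, under the sole assumption (\ref{int.1}).

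Theorem \ref{int1} follows from a semi-classical estimate. Let $P$ be given in local coordinates by
\begin{equation}\label{int.5}
P=\sum_{|\alpha|\le m}a_\alpha(x;h)(hD)^\alpha ,
\end{equation}
where the $a_\alpha$ stay in a bounded subset of $C^\infty$. Assume that the coefficients with $|\alpha|=m$ do not depend on $h$ and define a symbol $p_m$ satisfying (\ref{int.1}). A bounded spectral parameter can be included in $a_0$. We put $\Vert B^{-1}\Vert=\infty$ when $B$ is not invertible.

\begin{theo}\label{int3}
There are $C,h_0>0$ such that for $0<\delta\le h\le h_0$ and $t\ge\ln(1/\delta)$, the probability that
\begin{equation}\label{int.6}
\Vert\delta q\Vert_{L^\infty}\le 1\quad\hbox{and}\quad
\Vert(P+\delta q)^{-1}\Vert>\exp\Big(\frac{Ct^2}{h}\big(\ln\frac1h\big)^{n+2}\Big)
\end{equation}
is at most $e^{-t}$. The constants depend on the lower order coefficients only through their bounds.
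\end{theo}

\begin{remark}\label{int4}\rm
The factor $1/h$ is optimal. Take concentric balls $B_1\Subset B_2\Subset B_3$ in the interior of $X$, and a real $\phi\in C_0^\infty(B_2)$ equal to 1 on $B_1$. Let $P=e^{\phi/h}(-h^2\Delta)e^{-\phi/h}$. If $\Vert\delta q\Vert_{L^\infty}\ll h^2$, the Dirichlet problem gives a solution of $(-h^2\Delta+\delta q)w=0$ in $B_3$ that is close to 1 in $H^1$. Let $\chi\in C_0^\infty(B_3)$ be equal to 1 on $B_2$. Then $u=\chi e^{\phi/h}w$ satisfies $\Vert u\Vert\ge e^{1/h}/C$ and $\Vert(P+\delta q)u\Vert\le C$. So, unlike the full Gaussian matrices of \cite{BKMS}, random potentials cannot in general make the resolvent polynomially bounded.
\end{remark}

\begin{remark}\label{int5}\rm
Ellipticity alone does not give completeness. Seeley's operator $e^{ix}D_x+q$ on the circle \cite{Se} has empty spectrum unless $\int qe^{-ix}dx\in 2\pi{\bf Z}$. We do not decide whether completeness holds for {\it every} potential under the assumption (\ref{int.1}).
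\end{remark}

The proof of Theorem \ref{int3} combines two estimates for the Green function $G(x,y)$ of the perturbed operator. In Section \ref{de} we show that local averages of $G(x,y)G(y,x)$ are polynomially bounded. This is in the spirit of the a priori bounds of Aizenman and Molchanov \cite{AiMo}. In Section \ref{lo} we show that $G(y,x)$ cannot be much smaller than $e^{-1/h}$ throughout a product of two small balls, up to logarithms in the exponent. That is a quantitative unique continuation property, and it has to come from the randomness, since unique continuation can fail for smooth elliptic operators \cite{Pl}.

As in \cite{Sj1,Sj2}, we construct one good potential and pass to the random one by complex analysis. This passage loses a factor of roughly $\exp(h^{-n})$. We therefore apply it to a minor of $G$ of size roughly $h^{1-n}$, so that the loss for each row is roughly $\exp(h^{-1})$. The good potential is found by means of Gurvits' inequality for stable polynomials \cite{Gu}, discussed in Section \ref{st}.

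\section{Elliptic estimates with a variable parameter}\label{el}

Until Section \ref{en} we work in the setting of Theorem \ref{int3}, with $h$ small enough. The letters $c,C$ denote positive constants that may change from line to line. We write $d$ for the distance and $B(x,\rho)$ for the balls in $X$. Put
\begin{equation}\label{el.1}
A=h^{-m}P,\quad G_V=(A+V)^{-1},\quad \Lambda=\ln\frac1h,\quad \tau=\frac{C_0}{h},
\end{equation}
where the constant $C_0\ge 1$ will be fixed in Lemma \ref{el1}. We also fix two small lengths,
\begin{equation}\label{el.2}
\rho_0=h^{2n(m+1)},\qquad r=\rho_0^{n+2}.
\end{equation}

Let $\iota$ be an embedding of $X$ in a Euclidean space. By a {\it weight} we mean either the constant function $\omega=\tau$, or a function
\begin{equation}\label{el.3}
\omega(x)=\tau\Big(1+\sum_{y\in\{x_0,y_0\}}\big(|\iota(x)-\iota(y)|^2+r^2\big)^{-1/2}\Big)
\end{equation}
with $x_0,y_0\in X$. Uniformly for all weights,
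\begin{equation}\label{el.4}
\tau\le\omega\le\frac{3\tau}{r},\qquad
|\nabla^j\omega|\le C_j\,\omega\Big(\frac\omega\tau\Big)^j,\qquad
\int_X\omega^n dx\le C\tau^n\Lambda .
\end{equation}
In particular $1/\omega$ has Lipschitz constant ${\cal O}(1/\tau)$. Hence, for $0<a\le\tau^{1/2}$, we can cover $X$ by at most $Ca^{-n}\int\omega^ndx$ coordinate balls $B_i$ (intersected with $X$), with centers $x_i\in X$ and radii $a/\omega(x_i)$. The overlap is bounded independently of $a$, and there is a subordinate partition of unity $\chi_i$ with $|\nabla^j\chi_i|\le C_j(\omega/a)^j$.

Fix an $h$-independent differential operator $P_m$ with principal symbol $p_m$. We use the following classical consequence of (\ref{int.1}), see \cite{Ag,AgVi}. When $|\arg z|\ge\theta_0$ and $|z|$ is large, $P_m-z:{\cal D}\to L^2$ is bijective and
\begin{equation}\label{el.5}
\sum_{j=0}^m|z|^{1-j/m}\Vert\nabla^ju\Vert\le C\Vert(P_m-z)u\Vert,\qquad u\in{\cal D}.
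\end{equation}
Write $\Vert u\Vert_{\omega,B}^2=\sum_{j\le m}\Vert\omega^{m-j}\nabla^ju\Vert^2_{L^2(B)}$, and omit $B$ when $B=X$.

\begin{lemma}\label{el1}
If $C_0$ is large enough, then for every weight, $A+\omega^m:{\cal D}\to L^2$ is bijective and $\Vert u\Vert_\omega\le C\Vert(A+\omega^m)u\Vert$. The same holds for the transposed operator.
\end{lemma}
\begin{proof}
Apply (\ref{el.5}) to $\chi_iu$ with $z=-\omega(x_i)^m$. On $B_i$ we have $\omega=\omega(x_i)(1+{\cal O}(a/\tau))$. The coefficient of $D^\alpha$ in $A-P_m$ vanishes for $|\alpha|=m$, and is ${\cal O}(h^{|\alpha|-m})={\cal O}(C_0^{-1}\omega^{m-|\alpha|})$ otherwise. Taking the commutator with $\chi_i$ into account, we get
\[
\Vert\chi_iu\Vert_\omega\le C\Vert\chi_i(A+\omega^m)u\Vert
+C\Big(\frac1a+\frac1{C_0}+\frac a\tau\Big)\Vert u\Vert_{\omega,B_i}.
\]
Square and sum over $i$. The last term is absorbed when $a$ and $C_0$ are large constants and $h$ is small. The operator is a compact perturbation of $P_m-z:{\cal D}\to L^2$, so it has index 0 and is bijective. The transpose satisfies the same hypotheses.
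\end{proof}

\begin{lemma}\label{el2}
Let $0<\rho\le h$ and $|V|\le\rho^{-m}$, and assume that $G_V$ exists. Its kernel is of class $C^1$ in the interior, away from the diagonal. If $x$ and $y$ are at distance $\ge 5\rho$ from each other and from $\partial X$, then
\begin{equation}\label{el.6}
|G_V(x,y)|+\rho|\nabla_{x,y}G_V(x,y)|\le C\rho^{-n}\Vert 1_{B(x,2\rho)}G_V1_{B(y,2\rho)}\Vert .
\end{equation}
The right hand side is at most $C\sup|G_V|$, where the supremum is taken over $B(x,2\rho)\times B(y,2\rho)$.
\end{lemma}
\begin{proof}
After dilation by $1/\rho$, the operator $\rho^m(A+V)$ is uniformly elliptic, with smooth leading coefficients and bounded lower order ones. The same is true for its transpose. Since $m\ge 2$, the interior $L^p$ estimates bound the $C^1$ norm of a solution of the homogeneous equation by its $L^2$ norm on a larger ball. Apply this in the $x$ variable to $G_Vf$, with $f$ supported in $B(y,2\rho)$. By duality, this bounds $G_V(x,\cdot)$ and $\nabla_xG_V(x,\cdot)$ in $L^2(B(y,2\rho))$. These functions solve the transposed equation, so we can apply the same estimate in the $y$ variable.
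\end{proof}

\begin{prop}\label{el3}
Let $\omega$ be a weight and $G_*=G_{\omega^m}$. Consider points at distance $\ge r^2$ from $\partial X$.

\smallskip\noindent
(a) If $d(x,y)\ge r^2$, then $|\nabla^j_{x,y}G_*(x,y)|\le h^{-C_j}$.

\smallskip\noindent
(b) If $1\le R\le\tau^{1/2}$ and $d(x,y)\ge 2R/\omega(x)$, then $|G_*(x,y)|\le h^{-C}e^{-cR}$.

\smallskip\noindent
(c) Fix $C_1\ge 1$. Assume that $d(y,\partial X)\ge\tau^{1/2}/\omega(y)$. Let $B$ be a ball of radius at least $1/(C_1\omega(y))$, contained in $B(y,C_1/\omega(y))\setminus\{y\}$. Then $|G_*(x,y)|\ge c\,\omega(y)^{n-m}$ for some $x\in B$.
\end{prop}
\begin{proof}
Part (a) follows from the proof of Lemma \ref{el2} with $\rho=r^3$, since the dilated coefficients are now bounded in $C^\infty$.

For (b), let $u=G_*f$ with $f$ supported in $B(y,2r^3)$. Then $(A+\omega^m)u=0$ in $B(x,R/\omega(x))$. Put $B^j=B(x,ja/\omega(x))$, where $a$ is a large constant. Apply Lemma \ref{el1} to $\chi u$, where $\chi$ is equal to 1 on $B^j$ and supported in $B^{j+1}$. As long as $(j+1)a\le R$, we get
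\[
\Vert u\Vert_{\omega,B^j}\le C\Vert[A,\chi]u\Vert\le\frac Ca\Vert u\Vert_{\omega,B^{j+1}}\le\frac12\Vert u\Vert_{\omega,B^{j+1}}.
\]
Hence $\Vert u\Vert_{\omega,B^1}\le Ce^{-cR}\Vert f\Vert$, and (\ref{el.6}) gives (b).

For (c), use local coordinates and put $\lambda=\omega(y)$. Consider the distribution $v(\xi)=\lambda^{m-n}G_*(y+\xi/\lambda,y)$. Up to the smooth volume density, its value on a test function $\phi$ is $w(0)$, where
\[
w(\xi)=\lambda^m\big(G_*^t[\phi(\lambda(\cdot-y))]\big)(y+\xi/\lambda).
\]
The function $w$ solves the dilated transposed equation with right hand side $\phi$. It is bounded in $L^2(B(0,1))$ by Lemma \ref{el1}. By interior regularity $w(0)$ is bounded, so $v$ stays in a bounded subset of ${\cal D}'$ on every fixed ball.

Suppose that (c) fails along a sequence $h\to 0$. The derivatives of the dilated coefficients tend to 0 by (\ref{el.4}). After extracting a subsequence, $v$ therefore converges to a distribution $v_\infty$ on $\R^n$ with $p_\infty(D)v_\infty=c\,\delta_0$. Here $c\ne 0$ and $p_\infty$ is an elliptic polynomial of degree $m$. Moreover $v_\infty$ vanishes on some ball. Since $v_\infty$ is analytic in the connected set $\R^n\setminus\{0\}$, it is supported at the origin. Then $\widehat v_\infty$ is a polynomial with $p_\infty\widehat v_\infty=c$, which is impossible.
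\end{proof}

\section{Determinants and probabilistic estimates}\label{de}

Fix a weight $\omega$ and put
\[
|V|_\omega=\sup_X|V|/\omega^m,\qquad
{\cal V}=\{V\in C(X);\ |V|_\omega<99\},\qquad M=h^{-n}\Lambda^2 .
\]
Let $G_0=(A+\tau^m)^{-1}$. It is uniformly bounded from $L^2$ to $H^m$ by Lemma \ref{el1}.

We first make a reduction to finite rank, by piecewise polynomial approximation as in \cite{BiSo}. Take the covering of Section \ref{el} with a small constant $a$. If $u$ is orthogonal, on each $B_i$, to the polynomials of degree $<m$, then Poincar\'e's inequality gives $\Vert\omega^mu\Vert\le Ca^m\Vert u\Vert_{H^m}$. Imposing these conditions on $u=G_0f$, we find an orthogonal projection $\Pi$ in $L^2$ with
\begin{equation}\label{de.1}
\mathrm{rank\,}\Pi\le Ch^{-n}\Lambda,\qquad \Vert\omega^mG_0(1-\Pi)\Vert\le 1/200 .
\end{equation}
For $V\in{\cal V}$, define
\[
B_V=1+(V-\tau^m)G_0(1-\Pi),\qquad T_V=B_V^{-1}(V-\tau^m)G_0\Pi .
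\]
Then $\Vert B_V-1\Vert\le 1/2$ and $\Vert T_V\Vert\le h^{-C}$, and
\begin{equation}\label{de.2}
(A+V)G_0=B_V(1+T_V).
\end{equation}
The function $D(V)=\det(1+T_V)$ is holomorphic in ${\cal V}$. It vanishes precisely when $A+V$ is not invertible, and $D(\tau^m)=1$.

\begin{lemma}\label{de1}
(a) We have $|D|\le e^{CM}$ in ${\cal V}$. If $V\in{\cal V}$ and $\Vert G_V\Vert\le 1$, then $|D(V)|\ge e^{-CM}$.

\smallskip\noindent
(b) Let $f_j,g_j$, $1\le j\le J\le h^{-n}$, have $L^2$ norms $\le 1$. Then
\[
\Phi(V)=D(V)\det\Big(\int g_i\,G_Vf_j\,dx\Big)_{i,j}
\]
extends holomorphically to ${\cal V}$, and $|\Phi|\le e^{CM}$.
\end{lemma}
\begin{proof}
At most $Ch^{-n}\Lambda$ eigenvalues of $1+T_V$ differ from 1, and their moduli are $\le h^{-C}$. If $\Vert G_V\Vert\le 1$, then $(1+T_V)^{-1}=(1-(V-\tau^m)G_V)B_V$ also has norm $\le h^{-C}$. This gives (a).

For (b), put $R_-v=\sum v_jB_V^{-1}f_j$ and $R_+u=(\int g_iG_0u\,dx)_i$. By (\ref{de.2}) and Schur's formula,
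\[
\Phi(V)=\det\begin{pmatrix}1+T_V&R_-\\-R_+&0\end{pmatrix}.
\]
This operator on $L^2\oplus\C^J$ differs from the identity by an operator of rank $\le Ch^{-n}\Lambda$ and norm $\le h^{-C}$.
\end{proof}

Put $W=h^{-m}\delta q$, so that $P+\delta q=h^m(A+W)$. Let ${\cal E}$ be the event $\Vert\delta q\Vert_{L^\infty}\le 1$. On ${\cal E}$ we have $|W|_\omega\le 1$. From now on $t\ge\ln(1/\delta)\ge\Lambda$. We use only two properties of the law of $W$.

\smallskip\noindent
(G1) It is invariant under multiplication by $e^{i\theta}$.

\smallskip\noindent
(G2) For $0\ne b\in H^s(X)$ we can write $W=W'+\lambda\alpha b$, where $\alpha$ is a standard complex Gaussian variable independent of $W'$, and $\lambda\ge c\,h^{-m}\delta/\Vert b\Vert_{H^s}$ is a constant.

\smallskip\noindent
To get (G2), extend $b$ to $\sum b_j\epsilon_j\in H^s(\widetilde X)$ and take the component of $(\alpha_j)$ along the vector $(b_j/\sigma_j)\in\ell^2$.

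We also recall two facts from function theory, see \cite[Chapter I]{Le}. Fix $R>0$. Let $f$ be holomorphic for $|\zeta|<6R$, with $|f|\le e^{M'}$ and $|f(0)|\ge e^{-M'}$. Let $0<\varepsilon\le 1/2$.

\smallskip\noindent
(F1) (Cartan's estimate.) We have $\ln|f(\zeta)|\ge-CM'\ln(1/\varepsilon)$ for $|\zeta|\le R$, outside a union of discs whose radii have sum $\le\varepsilon$.

\smallskip\noindent
(F2) (From the Jensen and Borel--Carath\'eodory inequalities.) The function $f$ has at most $CM'$ zeros in $|\zeta|\le 2R$. If $|\zeta|\le R$ and $\zeta$ is at distance $\ge\varepsilon$ from them, then $|(f'/f)'(\zeta)|\le CM'\varepsilon^{-2}$.

\begin{lemma}\label{de2}
Let $\Phi$ be holomorphic in ${\cal V}$, with $|\Phi|\le e^{CM}$. Assume that there is a non-random $V_*$ with
\[
\tfrac12\le|V_*|_\omega\le 2,\qquad \Vert V_*\Vert_{H^s}\le h^{-C},\qquad |\Phi(V_*)|\ge e^{-CM}.
\]
Then, with a new constant $C$,
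\[
\Pro\big({\cal E}\cap\{\ln|\Phi(W)|<-Ct^2M\}\big)\le e^{-t}.
\]
\end{lemma}
\begin{proof}
For $W$ in ${\cal E}$, apply (F1) to $\zeta\mapsto\Phi(V_*+\zeta W)$, with $R=1$ and $\varepsilon=ce^{-t}$. The exceptional discs cover a fraction at most $e^{-t}/2$ of the unit circle. By (G1), the event
\[
{\cal E}_1={\cal E}\cap\{\ln|\Phi(V_*+W)|\ge-CtM\}
\]
satisfies $\Pro({\cal E}\setminus{\cal E}_1)\le e^{-t}/2$.

Next use (G2) with $b=V_*$, so that $\lambda\ge e^{-Ct}$, and fix $W'$. Suppose that the line $W'+\C V_*$ contains a point $W_1$ of ${\cal E}_1$. Every point of ${\cal E}$ on this line has the form $W_1+V_*+\zeta V_*$ with $|\zeta|\le 5$. Apply (F1) to $\zeta\mapsto\Phi(W_1+V_*+\zeta V_*)$, with $R=5$, $M'=CtM$ and $\varepsilon=\min(\lambda,1)e^{-t}/2$. We get $\ln|\Phi|\ge-Ct^2M$ outside a set of area $\le\pi\varepsilon^2$. The conditional probability of that set is at most $\varepsilon^2/\lambda^2\le e^{-t}/2$. Integration with respect to $W'$ completes the proof.
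\end{proof}

For each large integer $k$, fix a maximal $2^{-k}$-separated subset of $X$. To each of its points $x$ with $d(x,\partial X)\ge 10\cdot 2^{-k}$, attach a function $b\in C_0^\infty(B(x,2^{1-k});[0,1])$ that is equal to 1 on $B(x,2^{-k})$ and satisfies $\Vert b\Vert_{H^s}\le C2^{ks}$. Let ${\cal B}_k$ be the set of pairs $(b,b')$ of such functions whose centers are at distance $\ge 10\cdot 2^{-k}$. It has ${\cal O}(2^{2nk})$ elements.

\begin{prop}\label{de3}
On ${\cal E}$, outside an event of probability $\le e^{-t}$, the inverse $G=G_W$ exists, and for all $k$ and all $(b,b')\in{\cal B}_k$,
\begin{equation}\label{de.3}
\Big|\iint b(x)b'(y)G(x,y)G(y,x)\,dxdy\Big|\le e^{C(t+k)}.
\end{equation}
\end{prop}
\begin{proof}
We use the weight $\omega=\tau$. Apply Lemma \ref{de2} to $D$ and $V_*=\tau^m$. With $M'=Ct^2M\le e^{Ct}$, we get $|D(W)|\ge e^{-M'}$ on an event ${\cal E}_2\subset{\cal E}$ such that $\Pro({\cal E}\setminus{\cal E}_2)\le e^{-t}/2$.

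Let $\beta=\tau^m(b\pm b')$, so that $|\beta|_\omega=1$. Use (G2) in the direction $\beta$, where $\lambda\ge e^{-C(t+k)}$. If the line $W'+\C\beta$ contains a point $W_1$ of ${\cal E}_2$, apply (F2) with $R=2$ to $\zeta\mapsto D(W_1+\zeta\beta)$. It follows that $|\partial_\beta^2\ln D(W)|\le CM'\varepsilon^{-2}$ on ${\cal E}_2$, outside an event of probability $\le CM'\varepsilon^2/\lambda^2$. Take $\varepsilon=e^{-C'(t+k)}$, with $C'$ so large that the sum of these probabilities over all $k,b,b',\pm$ is $\le e^{-t}/2$. By polarization, we have outside the exceptional events
\begin{equation}\label{de.4}
|\partial_b\partial_{b'}\ln D(W)|\le e^{C(t+k)}.
\end{equation}

We now compute this derivative. Put $H=G_0(1-\Pi)B_W^{-1}$. This operator is uniformly bounded from $L^2$ to ${\cal D}$. By (\ref{de.2}) it is a two-sided inverse of $A+W$, modulo operators on $L^2$ and on ${\cal D}$ whose rank and norm are $\le h^{-C}$. In particular $G-H$ has finite rank. Differentiating (\ref{de.2}), we find
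\[
\partial_b\ln D=\tr(bG-bH),\qquad \partial_{b'}G=-Gb'G,\qquad \partial_{b'}H=-Hb'H .
\]
Hence
\begin{equation}\label{de.5}
\partial_b\partial_{b'}\ln D=\tr(bHb'H-bGb'G).
\end{equation}

Choose cutoff functions $\chi_1,\dots,\chi_{n+1}$ on the scale $2^{-k}$, all vanishing near $\mathrm{supp\,}b$, with $\chi_1=1$ near $\mathrm{supp\,}b'$ and $\chi_{j+1}=1$ near $\mathrm{supp\,}\chi_j$. Write $\equiv$ for equality modulo operators whose rank and norm are $\le(2^k/h)^C$. Since $[\chi_j,H]\equiv H[A,\chi_j]H$, we have $bH\chi_j\equiv-bH[A,\chi_j]H$. By iteration,
\[
bHb'\equiv(-1)^{n+1}\,bH[A,\chi_{n+1}]H\cdots[A,\chi_1]Hb' .
\]
Each factor $[A,\chi_j]H$ maps $L^2$ to $H^1$, so it belongs to the Schatten class of order $n+1$, with norm $\le(2^k/h)^C$. Thus the trace class norm of $bHb'$ is $\le(2^k/h)^C\le e^{C(t+k)}$. The two terms in (\ref{de.5}) are therefore separately of trace class. The trace of $bGb'G$ is the integral in (\ref{de.3}), so the proposition follows from (\ref{de.4}).
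\end{proof}

\section{Minors and stable polynomials}\label{st}

A polynomial is called {\it stable} if it does not vanish when all the variables have positive imaginary parts. Differentiation, identification of variables, and substitution of a real number for a variable take a stable polynomial to a stable polynomial or to 0, see \cite{Wa}. The following lemma is a rough form of Gurvits' inequality, and we follow his induction \cite{Gu}. Anari and Oveis Gharan \cite{AnOv} have used inequalities of this type to estimate sums of products of minors.

\begin{lemma}\label{st1}
Let $f(x)=\sum f_\kappa x^\kappa$ be a stable polynomial with $f_\kappa\ge 0$, of degree $\le d_i$ in $x_i$. Then for every multi-index $\kappa$,
\[
f_\kappa\ge\prod_i(d_i+1)^{-1}\ \inf_{x_1,x_2,\ldots>0}x^{-\kappa}f(x).
\]
\end{lemma}
\begin{proof}
In one variable, $f$ has only real zeros. By Newton's inequalities, its coefficients form a log-concave sequence whose support is an interval. If $\kappa$ is outside that interval, the infimum is 0. Otherwise there is $x>0$ for which $f_\kappa x^\kappa$ is the largest term of $f(x)$, and the inequality follows.

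In general, apply this in $x_1$, for fixed positive values of the other variables. The coefficient of $x_1^{\kappa_1}$ is the polynomial $\partial_1^{\kappa_1}f(0,x_2,\ldots)/\kappa_1!$, which is stable or 0. We conclude by induction.
\end{proof}

Let $k_0,K,J\ge 1$ be integers and let $\Theta$ be a set with $KJ$ elements. Put
\[
I=\{-k_0,\dots,k_0\}\times\Theta,\qquad I_\pm=\{\pm k_0\}\times\Theta,\qquad I_0=I\setminus(I_-\cup I_+),
\]
and $N=\#I$. An {\it edge} is a pair consisting of a tail $(k,\theta)\in I$ and a head $(k+1,\theta)\in I$. Thus $I$ is a union of $KJ$ chains going from $I_-$ to $I_+$. For a matrix ${\cal M}$ indexed by $I$, we write ${\cal M}_{E,F}$ for the submatrix with rows in $E$ and columns in $F$.

\begin{prop}\label{st2}
Let the edges be divided into $K$ classes. Let $E_l$ be the set of heads and $F_l$ the set of tails in class $l$. Assume that $|\det{\cal M}_{E_l,F_l}|\ge\eta$ for every $l$. Then there are sets $S\subset I_0$ and $S_\pm\subset I_\pm$, with $\#S_\pm=J$, such that
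\[
|\det{\cal M}_{S_+\cup S,\,S_-\cup S}|\ge 12^{-N/2}\eta .
\]
\end{prop}
\begin{proof}
Replace the rows with index in $I_-$ and the columns with index in $I_+$ by 0. This changes none of the minors in the statement. With $Z=\mathrm{diag\,}(x_i)_{i\in I}$, the Cauchy--Binet formula gives
\begin{equation}\label{st.1}
\det(Z+{\cal M}Z{\cal M}^*)=\sum_{\#E=\#F}|\det{\cal M}_{E,F}|^2\prod_{i\notin E}x_i\prod_{j\in F}x_j .
\end{equation}
This polynomial is stable, because $Z+{\cal M}Z{\cal M}^*$ has positive definite imaginary part when $Z$ does. Put $x_i=x_\pm$ for all $i\in I_\pm$, and call the resulting polynomial $f$. For it, the product $\prod(d_i+1)$ in Lemma \ref{st1} is at most $3^N$.

For positive values of the variables, $f$ is at least as large as each of the $K$ terms $(E,F)=(E_l,F_l)$ in (\ref{st.1}). So it is at least as large as their geometric mean. Every point of $I_0$ is a head once and a tail once. The points of $I_-$ are only tails, and those of $I_+$ are only heads. Consequently
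\[
f(x)\ge\eta^2\,x_-^{KJ+J}\,x_+^{KJ-J}\prod_{i\in I_0}x_i .
\]
By Lemma \ref{st1}, the coefficient in $f$ of the monomial on the right is at least $3^{-N}\eta^2$.

This coefficient is a sum of at most $4^N$ terms $|\det{\cal M}_{E,F}|^2$. In a non-vanishing term we have $E\cap I_-=F\cap I_+=\emptyset$. Comparing exponents, we then get $E\cap I_0=F\cap I_0$ and $\#(E\cap I_+)=\#(F\cap I_-)=J$. It suffices to take the largest term.
\end{proof}

\section{Lower bounds for the Green function}\label{lo}

In this section we prove:

\begin{prop}\label{lo1}
Let $x_0,y_0\in X$, with $d(x_0,y_0)\ge 4r$. On ${\cal E}$, outside an event of probability $\le e^{-t}$, the inverse $G_W$ exists and
\begin{equation}\label{lo.1}
\Vert 1_{B(y_0,r)}G_W1_{B(x_0,r)}\Vert\ge\exp\big(-Ct^2h^{-1}\Lambda^{n+2}\big).
\end{equation}
The constant is independent of $x_0,y_0$.
\end{prop}

We use the weight (\ref{el.3}) associated with $x_0,y_0$, and the operator $G_*$ of Proposition \ref{el3}. The first four steps are deterministic.

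\medskip\noindent
{\it Step 1. Chains from $x_0$ to $y_0$.}
Any two points of $X$ have a common neighborhood that is diffeomorphic to a compact convex body $\Omega\subset\R^n$. One can take a ball or a half ball if the points coincide, and a tube around an arc through them otherwise. Since $X\times X$ is compact, finitely many such charts suffice. We work in one that contains $x_0$ and $y_0$, and put $\ell=|x_0-y_0|$.

By convexity, $\Omega$ contains a ball of radius $2c_1\ell$ whose center $o$ is within $\ell/10$ of $(x_0+y_0)/2$. Here $c_1>0$ depends only on $\Omega$. In the hyperplane through $o$ orthogonal to $y_0-x_0$, take a cubic lattice of mesh $\ell/\tau$. Let $\Theta$ be the set of its points within $c_1\ell$ of $o$. Then $\#\Theta\asymp\tau^{n-1}$.

Put $\ell_k=\ell e^{-|k|/\tau}$. Let $k_0$ be the smallest positive integer with $\ell_{k_0}\le c_2r$, where $c_2$ is a small constant. For $|k|\le k_0$ and $\theta\in\Theta$, put
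\[
w_{k,\theta}=\begin{cases}x_0+e^{-|k|/\tau}(\theta-x_0),&k\le 0,\\ y_0+e^{-|k|/\tau}(\theta-y_0),&k\ge 0.\end{cases}
\]
These points fill a double cone with vertices $x_0$ and $y_0$. We index them by the set $I$ of Section \ref{st}. Their number satisfies
\begin{equation}\label{lo.2}
N\le Ch^{-n}\Lambda,\qquad\hbox{so that}\quad N!\,h^{-CN}\le e^{C'M}.
\end{equation}

The distance from $w_{k,\theta}$ to $\{x_0,y_0\}$ is $\asymp\ell_k$, so $\omega(w_{k,\theta})\asymp\tau/\ell_k$. By convexity, its distance to $\partial\Omega$ is at least $c_1\ell_k$. Two points with the same $k$ are at distance $\ge\ell_k/\tau$. For $k\ne k'$, their coordinates in the direction $y_0-x_0$ differ by at least $c\max(\ell_k,\ell_{k'})/\tau$.

For $i=(k,\theta)$, let $U_i$ be the ball with center $w_i$ and radius $c_3\ell_k/\tau$. If $c_2$ and $c_3$ are small, the concentric balls $3U_i$ are disjoint. Moreover $3U_i\subset B(x_0,r)$ for $i\in I_-$, and $3U_i\subset B(y_0,r)$ for $i\in I_+$. By Proposition \ref{el3} (c), we can choose points $z_i^0\in U_i$ successively along each chain, so that
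\begin{equation}\label{lo.3}
|G_*(z^0_{k+1,\theta},z^0_{k,\theta})|\ge h^{C_2}
\end{equation}
for some constant $C_2>0$.

\medskip\noindent
{\it Step 2. A large minor.}
For $z=(z_i)\in\prod 2U_i$, let ${\cal M}(z)$ be the matrix with entries $G_*(z_i,z_j)$ for $i\ne j$, and with zeros on the diagonal.

Let $R=C_3\Lambda$. Say that two edges {\it interfere} if the head $i$ of one and the tail $j$ of the other satisfy $d(z_i^0,z_j^0)<2R/\omega(z_i^0)$. The balls $U_i$ are disjoint and have radii $\asymp 1/\omega$. So each edge interferes with ${\cal O}(R^n)$ others. By greedy coloring, we can divide the edges into $K\le CR^n$ classes such that no two edges of the same class interfere.

By Proposition \ref{el3} (b), we can fix $C_3$ so that the entries of ${\cal M}(z^0)$ that couple two different edges of one class have modulus $\le h^{C_2}/(2N)$. By (\ref{lo.3}) and Gershgorin's theorem,
\[
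|\det{\cal M}(z^0)_{E_l,F_l}|\ge(h^{C_2}/2)^N
\]
for every class $l$. This remains true if we discard some of the chains. Discard fewer than $K$ of them, so that $\#\Theta=KJ$, where
\begin{equation}\label{lo.4}
c\,h^{1-n}\Lambda^{-n}\le J\le Ch^{1-n}.
\end{equation}
Proposition \ref{st2} provides sets $S$, $S_\pm$, with $\#S_\pm=J$, such that the function
\[
F(z)=\det{\cal M}(z)_{S_+\cup S,\,S_-\cup S}
\]
satisfies $|F(z^0)|\ge e^{-CM}$. In the rest of the section, products and integrals are taken over the indices in $S_-\cup S\cup S_+$, unless otherwise stated.

\medskip\noindent
{\it Step 3. From points to test functions.}
Choose $\chi_i\in C_0^\infty(2U_i)$ equal to 1 on $U_i$, with derivatives bounded by powers of $1/h$. For $\xi=(\xi_i)$ with $\xi_i\in\R^n$, put $\phi_i(x)=\chi_i(x)\exp(-\sqrt{-1}\,x\cdot\xi_i)$ and
\[
\widehat F(\xi)=\int F(z)\prod\phi_i(z_i)\,dz_i .
\]
The function $F$ is a sum of at most $N!$ products. Each variable $z_i$ occurs in at most two factors of each product. Proposition \ref{el3} (a) and integration by parts therefore give
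\[
|\widehat F(\xi)|\le e^{CM}\prod\langle\xi_i\rangle^{-s-2n-2}.
\]
Let $\Gamma=\sup_\xi|\widehat F(\xi)|\prod\langle\xi_i\rangle^{-s}$. Taking the geometric mean of the two bounds, we get
\[
|\widehat F(\xi)|\le e^{CM}\,\Gamma^{1/2}\prod\langle\xi_i\rangle^{-n-1}.
\]
By Fourier inversion, $|F(z^0)|\le e^{CM}\Gamma^{1/2}$. Hence $\Gamma\ge e^{-CM}$.

Now $\Vert\phi_i\Vert_{H^s}\le h^{-C}\langle\xi_i\rangle^s$. Choosing $\xi$ suitably and normalizing the $\phi_i$, we obtain functions $b_i\in C_0^\infty(2U_i)$ with
\begin{equation}\label{lo.5}
\Vert b_i\Vert_{H^s}=1,\qquad \Big|\int F(z)\prod b_i(z_i)\,dz_i\Big|\ge e^{-CM}.
\end{equation}

\medskip\noindent
{\it Step 4. A good potential.}
For $a=(a_l)_{l\in S}$ in the closed unit polydisc, put
\[
V_a=\omega^m+\sum_{l\in S}a_lb_l,\qquad
g(a)=\det\Big(\int b_i\,G_{V_a}b_j\,dx\Big)_{i\in S_+,\,j\in S_-}.
\]
The $b_l$ are uniformly bounded and have disjoint supports, and $\Vert G_*\Vert={\cal O}(h^m)$. So $G_{V_a}$ is given by a convergent Neumann series, and
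\begin{equation}\label{lo.6}
\Vert G_{V_a}\Vert\le 1,\qquad \tfrac12\le|V_a|_\omega\le 2,\qquad \Vert V_a\Vert_{H^s}\le h^{-C}.
\end{equation}

We identify the integral in (\ref{lo.5}) with a Taylor coefficient. This is Fredholm's formula for minors, with the diagonal removed as in Hilbert's version of the theory. We compute with formal power series in $a$, modulo the ideal generated by the $a_l^2$. With ${\bf a}=\mathrm{diag\,}(a_l)$ and ${\cal M}={\cal M}(z)$, Schur's formula reads
\begin{equation}\label{lo.7}
\begin{split}
&\det\begin{pmatrix}{\cal M}_{S_+,S_-}&{\cal M}_{S_+,S}\,{\bf a}\\ {\cal M}_{S,S_-}&1+{\cal M}_{S,S}\,{\bf a}\end{pmatrix}\\
&\quad=\det(1+{\cal M}_{S,S}{\bf a})\,
\det\big({\cal M}_{S_+,S_-}-{\cal M}_{S_+,S}\,{\bf a}(1+{\cal M}_{S,S}{\bf a})^{-1}{\cal M}_{S,S_-}\big).
\end{split}
\end{equation}
The coefficient of $\prod_{l\in S}a_l$ on the left is $\pm F(z)$. The entry $(i,j)$ of the last matrix is
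\[
\sum_{k\ge 0}(-1)^k\sum_{l_1,\ldots,l_k\in S\ \mathrm{distinct}}a_{l_1}\cdots a_{l_k}\,
G_*(z_i,z_{l_1})G_*(z_{l_1},z_{l_2})\cdots G_*(z_{l_k},z_j).
\]
Integrate each term against the $b_l(z_l)$, in the variables that occur in it. The result is the Neumann series of $\int b_iG_{V_a}b_j\,dx$, modulo the ideal.

Expand the last determinant in (\ref{lo.7}) as a sum of products of entries. In every contribution to $\prod_{l\in S}a_l$, each variable $z_l$ occurs either in the first determinant only or in exactly one of these entries. Thus the integral against $\prod b_l(z_l)$ factorizes. It follows that the integral in (\ref{lo.5}) is, up to sign, the coefficient of $\prod_{l\in S}a_l$ in $e(a)g(a)$, where
\[
e(a)=\sum_{E\subset S}\ \prod_{l\in E}a_l\int\det{\cal M}(z)_{E,E}\prod_{l\in E}b_l(z_l)\,dz_l .
\]
By Proposition \ref{el3} (a) and (\ref{lo.2}), we have $|e(a)|\le e^{CM}$ on the polydisc. Cauchy's inequality and (\ref{lo.5}) now give a point $a$ in the polydisc with
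\begin{equation}\label{lo.8}
|g(a)|\ge e^{-CM}.
\end{equation}

\medskip\noindent
{\it Step 5. The random potential.}
Consider
\[
\Phi(V)=D(V)\det\Big(\int b_i\,G_Vb_j\,dx\Big)_{i\in S_+,\,j\in S_-}.
\]
By Lemma \ref{de1}, (\ref{lo.6}) and (\ref{lo.8}), Lemma \ref{de2} applies to $\Phi$ with $V_*=V_a$. Also, $G_W$ exists almost surely on ${\cal E}$, as we see by letting $t\to\infty$ in Proposition \ref{de3}. The $b_i$ are mutually orthogonal and have $L^2$ norms $\le 1$. Hence on ${\cal E}$, outside an event of probability $\le e^{-t}$,
\[
e^{-Ct^2M}\le|\Phi(W)|\le e^{CM}\,\Vert 1_{B(y_0,r)}G_W1_{B(x_0,r)}\Vert^J .
\]
By (\ref{lo.4}) we have $M/J\le Ch^{-1}\Lambda^{n+2}$. This proves Proposition \ref{lo1}.\hfill$\Box$

\section{End of the proof}\label{en}

{\bf Proof of Theorem \ref{int3}.}
Fix a maximal $r$-separated subset of $X$. It has at most $h^{-C}\le e^{Ct}$ points. Apply Proposition \ref{de3}, and apply Proposition \ref{lo1} to all pairs of these points at distance $\ge 4r$. In both cases replace $t$ by a large constant multiple of $t$. We may then assume that we are in ${\cal E}$, outside an event of probability $\le e^{-t}$, and that $G=G_W$ satisfies (\ref{de.3}) and all these instances of (\ref{lo.1}). Denote the right hand side of (\ref{lo.1}) by $e^{-L_0}$, and put $L=\ln\Vert G\Vert$. Since $(P+\delta q)^{-1}=h^{-m}G$, it suffices to show that $L\le 3L_0$. We may assume that $L\ge 0$.

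We first find a place where the kernel is large. From $G=G_0(1-(W-\tau^m)G)$ we get $\Vert G\Vert_{L^2\to H^1}\le Ch^{-m}e^L$, and the same holds for the transpose. By the Sobolev and H\"older inequalities,
\[
\Vert 1_EG\Vert+\Vert G1_E\Vert\le C(\mathrm{vol\,}E)^{\frac1{2n}}h^{-m}e^L
\]
for every measurable set $E$. By (\ref{el.2}), this is ${\cal O}(h)e^L$ when $\mathrm{vol\,}E={\cal O}(\rho_0)$.

Remove from $X$ the points within $10\rho_0$ of $\partial X$. Divide the rest into cells of diameter $\le\rho_0$, such that each cell is within $10\rho_0$ of a bounded number of others. The contribution to $G$ from the boundary layer and from such pairs of neighboring cells has norm ${\cal O}(h)e^L$. The remaining part has norm $\ge e^L/2$. Hence there are points $x_*,y_*$, at distance $\ge 10\rho_0$ from each other and from $\partial X$, with $|G(x_*,y_*)|\ge ce^L$. Lemma \ref{el2} with $\rho=\rho_0$, together with the choice of $r$, gives
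\begin{equation}\label{en.1}
\Big|\frac{G(x,y)}{G(x_*,y_*)}-1\Big|\le\frac1{10},\qquad |G(y,x)|\le h^{-C}e^L,
\end{equation}
for $x\in B(x_*,10r)$ and $y\in B(y_*,10r)$.

Next we find a place in this region where $G(y,x)$ is almost constant and not too small. By (\ref{lo.1}) there are $x_1\in B(x_*,2r)$ and $y_1\in B(y_*,2r)$ with $|G(y_1,x_1)|\ge e^{-L_0}$. Let $j_0$ be the integer part of a large constant times $L+L_0$, and put $\rho=r/j_0$. For $0\le j\le j_0$, let
\[
m_j=\max\{|G(y,x)|;\ d(x,x_1)\le j\rho,\ d(y,y_1)\le j\rho\}.
\]
By (\ref{en.1}) we have $m_{j_0}\le 2^{j_0}m_0$. So $m_{j+1}\le 2m_j$ for some $j<j_0$. Let $(x_2,y_2)$ be a point where $m_j$ is attained. Lemma \ref{el2}, on the scale $\rho/4$, gives $|\nabla G(y,x)|\le Cm_j/\rho$ when $x$ and $y$ are within $\rho/4$ of $x_2$ and $y_2$ respectively. Therefore
\begin{equation}\label{en.2}
\Big|\frac{G(y,x)}{G(y_2,x_2)}-1\Big|\le\frac1{10},\qquad |G(y_2,x_2)|\ge e^{-L_0},
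\end{equation}
for $x\in B(x_2,c\rho)$ and $y\in B(y_2,c\rho)$.

Choose $k$ with $2^{-k}\asymp\rho$, and a pair $(b,b')\in{\cal B}_k$ supported in these two balls. By (\ref{en.1}) and (\ref{en.2}) there is no cancellation in the integral (\ref{de.3}). We get
\[
c\,2^{-2nk}e^{L-L_0}\le e^{C(t+k)}.
\]
Since $k\le C\Lambda+C\ln(L+L_0)$, it follows that
\[
L\le L_0+Ct+C\ln(L+L_0).
\]
For small $h$ this implies $L\le 3L_0$.\hfill$\Box$

\bigskip\noindent
{\bf Proof of Theorem \ref{int1}.}
We start with (ii). Let $h$ run through the negative powers of 2, and let $\Omega_h$ be the disc $|z|\le(4/h)^m$. For $z\in\Omega_h$, apply Theorem \ref{int3} to $P=h^m(P^0-z)$ with $\delta=h^m$. Put
\[
v(z)=\ln\Vert(P_q-z)^{-1}\Vert,\qquad a_h=Ch^{-1}\Lambda^{n+2},
\]
and let ${\cal E}_h$ be the event $\Vert q\Vert_{L^\infty}\le h^{-m}$. Then
\[
\Pro\big({\cal E}_h\cap\{v(z)>a_ht^2\}\big)\le e^{-t},\qquad t\ge m\Lambda .
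\]
For a fixed $K\ge m$ and small $h$, integration in $t$ gives
\[
{\bf E}\big[1_{{\cal E}_h}(v(z)-a_hK^2\Lambda^2)_+\big]\le\int_{K\Lambda}^\infty 2a_hte^{-t}dt\le h^{K-2}.
\]
Integrate over $z\in\Omega_h$, and use Markov's inequality and the Borel--Cantelli lemma. Almost surely, ${\cal E}_h$ holds for all small $h$. Hence almost surely, for all small $h$,
\begin{equation}\label{en.3}
\int_{\Omega_h}(v(z)-a_hK^2\Lambda^2)_+\,d\mathrm{Re}\,z\;d\mathrm{Im}\,z\le h^{K-2m-3}.
\end{equation}

Let $z$ be as in (ii), and choose $h$ with $h^{-m}\le|z|<(2/h)^m$. The function $v$ is subharmonic in the disc with center $z$ and radius $|z|^{-\nu}$. Take $K=2m\nu+2m+4$. The mean value inequality and (\ref{en.3}) give $v(z)\le a_hK^2\Lambda^2+1$, which is (\ref{int.3}). It is enough to consider integer values of $\nu$, so (ii) follows.

We turn to (iii). By (\ref{el.5}), for $c$ large, the spectrum of $Q$ lies in the open sector $|\arg z|<\theta_0$, and $\Vert(z-Q)^{-1}\Vert\le C/\langle z\rangle$ outside it. The singular values of $Q^{-1}$ are ${\cal O}(j^{-m/n})$. By Weyl's inequality, $Q$ therefore has ${\cal O}(k^{n/m})$ eigenvalues of modulus $\le k+2$. So we can choose $r_k\in\,]k,k+1[$ such that the circle $|z|=r_k$ avoids the spectrum and, for large $k$, is at distance $\ge k^{-n/m-1}$ from it.

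We have
\[
e^{-tQ^\gamma}\Pi_k=\frac1{2\pi i}\int e^{-tz^\gamma}(z-Q)^{-1}dz,
\]
where the integral is over the boundary of $\{r_{k-1}<|z|<r_k,\ |\arg z|<\theta_0\}$. By (ii), for large $k$ the norm of this operator is at most
\[
\exp\big(-t\cos(\gamma\theta_0)(k-1)^\gamma+Ck^{1/m}(\ln k)^{n+4}\big).
\]
This is summable, since $\gamma>1/m$ and $\gamma\theta_0<\pi/2$. The integrals over the circular arcs tend to 0 for the same reason. So the sum $U(t)$ of the series is the corresponding integral over the boundary $\Sigma$ of the whole sector.

Put $\varepsilon=t^{1/\gamma}$ and $\psi(z)=e^{-z^\gamma}-(1+z)^{-1}$. Then
\[
U(t)-(1+\varepsilon Q)^{-1}=\frac1{2\pi i}\int_\Sigma\psi(\varepsilon z)(z-Q)^{-1}dz .
\]
The right hand side is uniformly bounded, because $\int_\Sigma|\psi(z)|\,|dz|/|z|<\infty$. For $u\in{\cal D}$, write $(z-Q)^{-1}u=z^{-1}u+z^{-1}(z-Q)^{-1}Qu$. The first term contributes 0 by Cauchy's theorem. The contribution of the second tends to 0 with $\varepsilon$, by dominated convergence. Since ${\cal D}$ is dense and $(1+\varepsilon Q)^{-1}\to 1$ strongly, we get (\ref{int.4}).

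Each term in (\ref{int.4}) is a finite linear combination of generalized eigenfunctions, so (i) follows.\hfill$\Box$

\bigskip\noindent
{\bf Proof of Corollary \ref{int2}.}
Let $(u_j)$ be a dense sequence in $L^2$. Let $O_{j,k}$ be the set of $V\in C(X)$ such that the distance from $u_j$ to the span of the generalized eigenfunctions of $P^0+V$ is less than $1/k$. This condition involves only the spectral projection for some bounded contour, and that projection depends continuously on $V$. So $O_{j,k}$ is open in $C(X)$.

Let $V_0\in C^\infty(X)$, $l\in{\bf N}$ and $\varepsilon>0$. Take $s_0$ in (\ref{int.2}) so large that $q\in C^l$ almost surely. Then multiply the $\sigma_j$ by a small constant, so that $\Vert q\Vert_{C^l}<\varepsilon$ with positive probability. Theorem \ref{int1}, applied to $P^0+V_0$, gives such a $q$ with $V_0+q\in O_{j,k}$. Since $O_{j,k}$ is open, we can replace $q$ by a smooth approximation in $C^l$.

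Thus $O_{j,k}\cap C^\infty(X)$ is open and dense in $C^\infty(X)$. The set in the corollary is the intersection of these sets over all $j,k$, and Baire's theorem applies.\hfill$\Box$

\end{document}
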